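\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Poi}{Poi}

\title{On Rounding Matchings and Matroid Intersections\\ with Constant Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A correlated rounding scheme rounds all points of a polytope with one random
seed.  Its stretch is the worst ratio between the expected distance of two
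outputs and the \(\ell_1\) distance of the inputs.  Constant stretch was
recently established for the hypersimplex, which is defined by a single
cardinality constraint.  We prove constant-stretch theorems for matchings and
for matroid intersection.  For every graph, the matching polytope scaled by
\(1-\varepsilon\) has a scheme that always outputs a matching, preserves every
marginal exactly, and satisfies
\[
  \E\abs{A(x)\triangle A(y)}\le C(\varepsilon)\norm{x-y}_1,
\]
where \(C(\varepsilon)\) does not depend on the graph.  The same holds for
subgraphs with arbitrary upper bounds on the degrees.  For the intersection of
two arbitrary matroids, we obtain stretch depending only on \(\varepsilon\),
with marginals that never exceed \(x\) and retain a \(1-\varepsilon\) fraction
of its mass.  A loss is necessary in both settings: at \(\varepsilon=0\),
bipartite graphs on \(n\) vertices already require stretch \(\Omega(n)\).
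\end{abstract}

\section{Introduction}

Dependent rounding turns a fractional solution into a random feasible set
without changing its marginals.  It is used most often for degree constraints
in graphs, for matroids, and for their combinations
\cite{GKPS06,CVZ10,CVZ11}.  When the fractional solution changes over time, or
varies among related scenarios, the rounded set should not change much more
than the fractional one does.  Correlated rounding asks for this guarantee in
its strongest form: the output depends only on the current input and on a seed
drawn once.

Let \(\cF\) be a family of subsets of a finite set \(E\), identified with their
indicator vectors, and let \(Q\subseteq\conv\cF\).  A random map
\(A\colon Q\to\cF\) has \emph{stretch} at most \(\alpha\) if
\[
  \E\abs{A(x)\triangle A(y)}\le\alpha\norm{x-y}_1
  \qquad\forall x,y\in Q.
\]
It is a \emph{correlated rounding scheme} for \(Q\) if
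\(\P[e\in A(x)]=x_e\) for all \(x\in Q\) and \(e\in E\).

For the simplex this is classical correlated sampling
\cite{Keyfitz51,KT02,Holenstein07}.  For the hypersimplex, where \(\cF\)
consists of the \(k\)-subsets of \([n]\), Chen et al.\ \cite{Chen17} obtained
stretch \(O(\log n)\).  Naor et al.\ \cite{Naor26} obtained \(O(\log k)\) and
also treated partition matroids.  Anari, Haqi, and Ma \cite{AHM26} proved
stretch \(6\) under a covariance conjecture.  Cesari and Colomboni \cite{CC26}
gave the first unconditional constant and then proved that conjecture.

In all of these results each element lies in one cardinality constraint, and
one exchange repairs a disagreement.  When each element lies in two
constraints, a disagreement travels along an alternating path, which can be as
long as the instance.  The stable rounding methods of Kumabe and Yoshida
\cite{KY23} and of Liu, Velegkas, Yoshida, and Zhou \cite{LVYZ24} for bipartite
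graphs give up a factor of at least \(2\) in their guarantees.  Yoshida and
Zhang \cite{YZ25} lose only a factor \(1-\varepsilon\), in general graphs, by
sparsifying a fractional matching and sampling from a Gibbs distribution.
Their method preserves the size of the matching rather than its marginals, and
the Gibbs step costs a factor \((\varepsilon^{-1}\log n)^{O(1/\varepsilon)}\)
in stability.  We show that the marginals can be preserved at a cost that does
not depend on the instance at all.

The sampler for matchings is short.  It replaces each edge \(e\) by a Poisson
number of copies, with mean slightly below \(qx_e\) for a constant \(q\).  It
tries to edge-color the resulting multigraph with \(q\) colors, and it outputs
a random color class.  The coloring is produced by a constant number of rounds
of blind random moves.  Each round recolors a few edges locally, erases the
colors of a tiny fraction of the edges, and swaps two colors on a random half
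of their components.

Write \(P(G)\) for the convex hull of the matchings of a graph \(G=(V,E)\).

\begin{theorem}[Matchings]\label{thm:matching}
For every \(\varepsilon\in(0,1/2]\) there is a constant \(C(\varepsilon)\) such
that, for every graph \(G\), the polytope \((1-\varepsilon)P(G)\) has a
correlated rounding scheme with stretch at most \(C(\varepsilon)\).  That is,
for all \(x,y\in(1-\varepsilon)P(G)\), the set \(A(x)\) is a matching,
\[
  \P[e\in A(x)]=x_e\quad\forall e\in E,
  \qquad\text{and}\qquad
  \E\abs{A(x)\triangle A(y)}\le C(\varepsilon)\norm{x-y}_1 .
\]
One can take
\(C(\varepsilon)=\exp\exp O(\varepsilon^{-3}\log(1/\varepsilon))\).
\end{theorem}

For positive integers \((b_v)_{v\in V}\), let \(P_b(G)\) be the convex hull of
the edge sets in which every vertex \(v\) has degree at most \(b_v\).  The
at-most-\(k\) polytope of \cite{Naor26,AHM26} is the case of a star.

\begin{corollary}[Degree constraints]\label{cor:degree}
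For every \(\varepsilon\in(0,1/2]\), every \(G\), and every \(b\), the polytope
\((1-\varepsilon)P_b(G)\) has a correlated rounding scheme whose stretch is
bounded by a function of \(\varepsilon\) alone.
\end{corollary}

Thus any fractional online algorithm over \(P_b(G)\) can be made integral
against an oblivious adversary by a memoryless rounding rule.  Every
nonnegative linear reward, even one revealed later, is preserved in expectation
up to the factor \(1-\varepsilon\), and the expected movement grows by a
constant factor.

\begin{theorem}[Two matroids]\label{thm:matroid}
Let \(P\) be the convex hull of the common independent sets of two matroids on
\(E\), let \(w\in\R_{\ge0}^E\), and let \(\varepsilon\in(0,1/2]\).  There is a
random map \(A\) from \(P\) to common independent sets, with stretch
\(\exp O(\varepsilon^{-6}\log(1/\varepsilon))\), such that for every
\(x\in P\),
\[
  \P[e\in A(x)]\le x_e\quad\forall e\in E,
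  \qquad\text{and}\qquad
  \E\,w(A(x))\ge(1-\varepsilon)\,w\cdot x .
\]
If the first condition is relaxed to
\(\P[e\in A(x)]\le O(\varepsilon^{-2})x_e\), then stretch
\(O(\varepsilon^{-6})\) is possible.
\end{theorem}

For \(w=\one\), the marginal vector is within \(\varepsilon\norm{x}_1\) of
\(x\) in \(\ell_1\).  The stretch is independent of the ground set, the ranks,
and the weights.

\begin{proposition}[A loss is necessary]\label{prop:lower}
In Theorems~\ref{thm:matching} and~\ref{thm:matroid}, the stretch must be
\(\Omega(1/\varepsilon)\), even for bipartite matchings.  With
\(\varepsilon=0\), there are bipartite graphs on \(n\) vertices that require
stretch \(\Omega(n)\).
\end{proposition}

\paragraph{Scope of the results.}
The constants are large, and we do not know whether Theorem~\ref{thm:matching}
holds with stretch polynomial in \(1/\varepsilon\).
Theorem~\ref{thm:matroid} bounds the lost marginal mass on average, not for
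each element.  For fixed \(\varepsilon\), its sampler solves a constant number
of weighted matroid intersection problems.  The matching sampler runs in
expected linear time for fixed \(\varepsilon\), and on input \(x\in P(G)\) its
marginals lie between \((1-\varepsilon)x\) and \(x\).  A final thinning step
makes them exact.  That step uses their true values, and we make no efficiency
claim for it.

\paragraph{Proof idea.}
For matchings, the marginals are nearly correct as soon as every copy is likely
to receive a color.  Kahn's theorem \cite{Kahn96} shows that, asymptotically,
degrees and odd sets are the only obstructions to coloring.  The difficulty is
to find a coloring stably.  Combinatorial proofs swap colors along long
alternating paths.  Cutting such paths makes them short, as in
\cite{AFK02,CVZ11}, but if each path is cut in order to color one new edge,
then nothing is gained.

We therefore swap all components of a color pair simultaneously and at random,
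as in the dynamics of Wang, Swendsen, and Koteck\'y \cite{WSK89}.  An uncolored
edge now has no control over the distant parts of its alternating paths.  We
show that it needs none.  It has a strategy of bounded length that gets it a
color whatever happens far away, and the random moves follow this strategy with
probability bounded below.  The strategy grows and then dismantles a Tashkinov
tree \cite{Tashkinov00}, using spare colors as in \cite{SS08} and adapting the
treatment of closed trees in \cite{Scheide10,CYZ11}.  Its success probability
does not depend on the lengths of the paths.  We can therefore fix the number
of rounds first, and only then choose a cutting rate so small that few edges
are ever cut.

For two matroids there are no such color swaps, and we build a stable optimizer
instead.  We perturb the weights and split a few random elements into two
halves, each constrained by only one matroid.  When one weight changes, at most
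four halves enter or leave the optimal solution.  A one-dimensional integration
shows that an element is not much more likely to change when it is whole than
when it is split.  Hence the expected total change is bounded.  Related
stability of the set of covered vertices in a matching is used in
\cite{YZ25,Behnezhad26}.  A constant number of calls to the optimizer, with
weights set by online gradient ascent \cite{Zinkevich03}, then gives an
approximate convex decomposition in the spirit of \cite{CV02}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the common tools.
Section~\ref{sec:sampler} defines the matching sampler,
Section~\ref{sec:steering} shows that it colors each copy with high
probability, and Section~\ref{sec:disagreement} bounds its stretch.
Section~\ref{sec:splitting} constructs the stable optimizer, and
Section~\ref{sec:two} turns it into a sampler.  Section~\ref{sec:main}
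completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write \(x(S)=\sum_{e\in S}x_e\) and \(t^+=\max(t,0)\).  A point of \(P(G)\)
has mass at most \(1\) at each vertex, and mass at most \((\abs U-1)/2\) inside
each vertex set \(U\) of odd size.  The polytope of a matroid with rank
function \(r\) is \(\{x\ge0: x(S)\le r(S)\ \forall S\}\).  By Edmonds' theorem,
the intersection of two matroid polytopes is the convex hull of the common
independent sets.  See \cite{Schrijver03} for this and for the polymatroid
greedy algorithm.

\paragraph{Poisson copies.}
Fix a rate \(\lambda>0\).  For each \(e\in E\), the seed contains an
independent unit-rate Poisson process on \([0,\lambda]\), whose points are the
\emph{copies} of \(e\).  Let \(S(x)\) contain, for each \(e\), the copies in
\([0,\lambda x_e]\).  Then
\begin{equation}\label{eq:copies}
  \E\abs{S(x)\triangle S(y)}=\lambda\norm{x-y}_1 .
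\end{equation}
We fix an ordering of all copies.  Every later random choice uses independent
variables attached to a copy, a vertex, or a round, and these variables are
shared by all inputs.

We use the Mecke formula \cite[Chapter~4]{LP17}.  For \(h\ge0\) that does not
depend on the positions of the points, the expected sum of
\(h(f_1,\ldots,f_j;S(x))\) over tuples of distinct copies in \(S(x)\) equals
\[
  \sum_{e_1,\ldots,e_j}\Bigl(\prod_{i=1}^j\lambda x_{e_i}\Bigr)\,
  \E\,h\bigl(f_1,\ldots,f_j;S(x)\cup\{f_1,\ldots,f_j\}\bigr),
\]
where in this display \(f_i\) is a new copy of \(e_i\).

\begin{lemma}[Thinning]\label{lem:thinning}
Let \(\cF\) be closed under taking subsets, let \(P=\conv\cF\), and let
\(\varepsilon\le1/2\).  Suppose \(A\colon P\to\cF\) has stretch \(\alpha\) and
marginals \(p(x)\ge(1-\varepsilon)x\).  Then \((1-\varepsilon)P\) has a
correlated rounding scheme with stretch at most \(4\alpha+1\).
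\end{lemma}

\begin{proof}
On input \(z=(1-\varepsilon)x\), keep \(e\in A(x)\) if a shared uniform
variable for \(e\) is at most \(z_e/p_e(x)\).  The marginals become \(z\).
Consider a second input \(z'=(1-\varepsilon)x'\), and write \(p=p(x)\) and
\(p'=p(x')\).  If \(0<p_e\le p'_e\), thinning creates a new disagreement at
\(e\) with probability at most
\[
  p_e\Bigl|\frac{z_e}{p_e}-\frac{z'_e}{p'_e}\Bigr|
  \le\abs{z_e-z'_e}+\abs{p_e-p'_e}.
\]
The case \(0<p'_e\le p_e\) is symmetric, and no new disagreement arises if
either marginal is zero.  Since \(\norm{p-p'}_1\le\alpha\norm{x-x'}_1\), the
expected distance is at most \(2\alpha\norm{x-x'}_1+\norm{z-z'}_1\).
\end{proof}

\section{The Recoloring Sampler}\label{sec:sampler}

Fix \(\gamma\in(0,1/10]\) and put \(s=\lfloor2/\gamma\rfloor+1\).  Choose an
integer \(q=O(\gamma^{-3}\log(1/\gamma))\) with
\begin{equation}\label{eq:q}
  s\le\gamma q/2,
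  \qquad
  \bigl(2+s(sq)^s\bigr)\exp(-\gamma^2q/8)\le\gamma .
\end{equation}
Then set
\[
  \lambda=(1-2\gamma)q,\qquad
  p=q^{-2s^2},\qquad
  T=3s\bigl\lceil p^{-3s}\ln(1/\gamma)\bigr\rceil,\qquad
  \rho=\gamma/T .
\]

Given \(x\in P(G)\), view \(S(x)\) as a multigraph on \(V\).  Delete every copy
that meets a vertex of degree more than \((1-\gamma)q\), and call the result
\(H\).  Let \(B(v)\) be the set of vertices within distance \(s\) of \(v\) in
\(H\).  A ball of radius \(r\) in \(H\) has at most \(q^{r+1}\) vertices.

A \emph{coloring} assigns colors in \([q]\) to some of the copies in \(H\), so
that copies with a common end have different colors.  A color is
\emph{missing} at \(v\) if no copy at \(v\) has it.  At least \(\gamma q\)
colors are missing at every vertex.  For colors \(a\ne c\), the copies colored
\(a\) or \(c\) form vertex-disjoint paths and cycles, the
\emph{\(ac\)-components}.  Swapping \(a\) and \(c\) on a component gives
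another coloring.

The sampler starts with no copy colored and runs \(T\) independent rounds.
Each round has three steps.
\begin{enumerate}
\item \emph{Local step.}  Each vertex wakes with probability \(q^{-3s}\).  It
  is \emph{active} if it wakes and no other vertex within distance \(2s\)
  does.  A \emph{move} at \(v\) assigns new colors to at most \(s\) copies
  with both ends in \(B(v)\), so that the result is a coloring.  These copies
  may be colored or uncolored beforehand, and the empty move is allowed.  Each
  active vertex makes a uniformly random move, by using its shared uniform
  variable to select from the lexicographically ordered list of moves.
\item \emph{Cut step.}  Each copy is \emph{cut} with probability \(\rho\).  A
  cut copy stays in \(H\) but loses its color.
\item \emph{Swap step.}  One uniformly random pair of distinct colors
  \(\{a,c\}\) is drawn for the whole graph.  Each copy tosses a fair coin, and
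  each \(ac\)-component is swapped if the coin of its first copy shows heads.
\end{enumerate}
The balls of active vertices are disjoint, so their moves are compatible.  At
the end, the sampler draws a uniformly random color.  Its output \(A_0(x)\) is
the set of edges of \(G\) that have a copy of that color, which is always a
matching.

Call a copy \(f\in S(x)\) \emph{good} if \(f\in H\) and the following holds.
Every set \(U\) of odd size at most \(s\) that contains both ends of \(f\) and
induces a connected subgraph of \(H\) spans at most
\((1-\gamma)q(\abs U-1)/2\) copies of \(H\).

\begin{lemma}[Good copies]\label{lem:good}
The expected number of good copies of an edge \(e\) is at least
\((1-\gamma)\lambda x_e\).
\end{lemma}

\begin{proof}
If \(m\ge1\) and \(Z\) is Poisson with mean at most \(\lambda m\), then
\eqref{eq:q} and Bernstein's inequality give
\begin{equation}\label{eq:tail}
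  \P[Z+s>(1-\gamma)qm]
  \le\P[Z>\lambda m+\gamma qm/2]
  \le\exp(-\gamma^2q/8).
\end{equation}
By the Mecke formula and the case \(m=1\), the expected number of copies of
\(e\) deleted in forming \(H\) is at most
\(2\lambda x_e\exp(-\gamma^2q/8)\).

Any other copy \(f\) that is not good lies in a violating set \(U\).  This set
can be grown from \(f\) by a sequence of \(j=\abs U-2\) further copies, each
attaching one new vertex.  The edges meeting a set of at most \(s\) vertices
have total rate at most \(s\lambda\).  Hence the sequences of length \(j\) that
start from \(e\) have total rate at most \(\lambda x_e(sq)^j\).  In the Mecke
formula for one such sequence, \(U\) spans at most \(s\) added copies, together
with a Poisson number of mean at most \(\lambda(\abs U-1)/2\).  Apply
\eqref{eq:tail} with \(m=(\abs U-1)/2\), sum over \(j\le s\), and use
\eqref{eq:q}.
\end{proof}

\section{The Steering Bound}\label{sec:steering}

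In this section \(H\) is fixed, and \(f\) is a good copy with ends \(v_1,v_2\).
We show that, starting from any coloring, \(f\) receives a color within \(3s\)
rounds with probability at least \(p^{3s}\).

A \emph{plan} for one round has two parts.  Before the round, it names a pair
of colors and a set \(U\subseteq B(v_1)\) with \(\abs U\le s\).  It then sees
all random choices of the round except the move at \(v_1\) and the coins.  At
that point it names a move at \(v_1\) that changes only copies inside \(U\),
and it specifies which of the resulting components meeting \(U\) are to be
swapped.  The round \emph{follows} the plan if \(v_1\) is active, no copy
meeting \(U\) is cut, and the pair, the move, and the swaps of components
meeting \(U\) are as specified.  In such a round, copies meeting \(U\) change
only as planned, because the balls of other active vertices avoid \(B(v_1)\).

\begin{lemma}[Following a plan]\label{lem:plan}
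Conditional on the past, a round follows any given plan with probability at
least \(p\).
\end{lemma}

\begin{proof}
The vertex \(v_1\) is active with probability at least
\(q^{-3s}(1-q^{-3s}q^{2s+1})\ge q^{-3s}/2\).  Independently, the pair is correct
with probability at least \(q^{-2}\), and no copy meeting \(U\) is cut with
probability at least \(1-sq\rho\ge1/2\).  Now condition on everything except
the move at \(v_1\) and the coins.  There are at most \(q^{s+2}\) copies inside
\(B(v_1)\), hence at most \((1+q^{s+3})^s\le q^{s(s+4)}\) moves.  Once the move
is made, at most \(s\) components meet \(U\), and they use distinct coins.  The
product of these bounds is at least \(q^{-(s^2+8s+4)}\), which is at least
\(p\) because \(s\ge21\).
\end{proof}

Suppose \(f\) is uncolored.  A \emph{tree of size} \(j\ge2\) consists of
distinct vertices \(v_1,\ldots,v_j\) and copies \(f_3,\ldots,f_j\) with
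distinct colors \(a_3,\ldots,a_j\), such that for every \(i\ge3\):
\begin{itemize}
\item \(f_i\) joins \(v_i\) to one of \(v_1,\ldots,v_{i-1}\);
\item \(a_i\) is missing at one of \(v_1,\ldots,v_{i-1}\).
\end{itemize}
The colors \(a_3,\ldots,a_j\) are \emph{reserved}.  A \emph{conflict} is an
unreserved color that is missing at two vertices of the tree.  The ends of
\(f\) form a tree of size \(2\).  In the plans below, \(U\) is always the
vertex set of the current tree.  Changes at \(U\) that involve only unreserved
colors preserve the tree.

In a tree of size at most \(s\), every vertex misses at least
\(\gamma q-s\ge\gamma q/2\) unreserved colors.  Since \(s\gamma/2>1\), every
tree of size \(s\) has a conflict.

\begin{lemma}[Growing a tree]\label{lem:grow}
If a tree of size \(j<s\) has no conflict, then at most one planned round
produces a tree of size \(j+1\).
\end{lemma}

\begin{proof}
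Call a color \emph{free} if it is unreserved and missing somewhere in \(U\).
If a copy leaving \(U\) has a free color, add it to the tree.  So assume that
no free color leaves \(U\).  Each free color is missing at exactly one vertex
of \(U\), and it matches the other vertices of \(U\) among themselves.  Thus
\(j\) is odd, and every free color has \((j-1)/2\) copies inside \(U\).

There are more than \((1-\gamma)q\) unreserved colors, and \(f\) is good.  Hence
some unreserved color \(c\) has fewer than \((j-1)/2\) copies inside \(U\).
This color is not free, so it appears at every vertex of \(U\).  The number of
copies of color \(c\) leaving \(U\) is therefore odd and at least \(3\).

Fix a free color \(a\) and name the pair \(\{a,c\}\).  Apply the moves at the
other active vertices and the cuts.  Consider the subgraph formed by the copies
of color \(a\) or \(c\) that have at most one end in \(U\).  It consists of
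paths and cycles.  Since \(a\) does not leave \(U\), every vertex of \(U\) has
degree at most \(1\) in this subgraph, and an odd number of them have degree
\(1\).  So some path of the subgraph has one end \(v\in U\) and no other vertex
in \(U\).

Let \(a'\) be a free color missing at \(v\).  As the move at \(v_1\), exchange
\(a\) and \(a'\) on all copies inside \(U\), doing nothing if \(a'=a\).  This
changes fewer than \(s\) copies, and it gives a coloring because neither color
leaves \(U\).  Now \(a\) is missing at \(v\), so the chosen path is an entire
\(ac\)-component.  Swap it, and swap no other component meeting \(U\).  Then
\(c\) is missing at \(v\), while at least two copies leaving \(U\) still have
color \(c\).  Add one of them to the tree.
\end{proof}

\begin{lemma}[Shrinking a tree]\label{lem:shrink}
If a tree of size \(j\), with \(3\le j\le s\), has a conflict, then at most two
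planned rounds produce a tree of size \(j-1\) with a conflict.  If a tree of
size \(2\) has a conflict, then one planned round colors \(f\).
\end{lemma}

\begin{proof}
For a tree of size \(2\), the move assigns the conflict color to \(f\).  Here,
and in any other round that needs only a move, we name an arbitrary pair and
swap no component meeting \(U\).

Let \(j\ge3\), and let \(c\) be a conflict.  If \(c\) is missing at two of the
first \(j-1\) vertices, drop \(v_j\).  Otherwise \(c\) is missing at \(v_j\)
and at an earlier vertex \(z\).  Let \(u\) be the other end of \(f_j\).

Suppose first that \(c\) is missing at \(u\).  The move recolors \(f_j\) with
\(c\), after which \(a_j\) is missing at \(u\).  It was already missing at some
vertex before \(v_j\), and that vertex is not \(u\).  So \(a_j\) is a conflict
for the tree on the first \(j-1\) vertices, in which it is not reserved.

Suppose next that \(c\) appears at \(u\), so that \(u\ne z\).  Choose an
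unreserved color \(a\) missing at \(u\).  Name the pair \(\{a,c\}\), make the
empty move, and among the components meeting \(U\) swap only that of \(u\).
This component is a path with one end at \(u\).  Since \(v_j\) and \(z\) miss
\(c\), neither is an interior vertex, so at most one of them lies on the path.
After the swap, \(c\) is missing at \(u\) and at one or both of \(z,v_j\).  If
it is missing at \(z\), drop \(v_j\).  Otherwise use a second round as in the
previous paragraph.
\end{proof}

\begin{lemma}[Marginals]\label{lem:marginals}
For all \(x\in P(G)\) and \(e\in E\),
\[
  (1-5\gamma)x_e\le\P[e\in A_0(x)]\le x_e .
\]
\end{lemma}

\begin{proof}
Suppose a good copy \(f\) is uncolored.  Start from the tree of size \(2\),
grow it until it has a conflict, shrink it back, and color \(f\).  This takes
at most \(3s\) planned rounds.  By Lemma~\ref{lem:plan}, each block of \(3s\)
rounds that begins with \(f\) uncolored gives it a color at some time with
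conditional probability at least \(p^{3s}\).  By the choice of \(T\), the
probability that \(f\) never receives a color is at most \(\gamma\).  A colored
copy becomes uncolored only by being cut, and \(f\) is ever cut with
probability at most \(T\rho=\gamma\).  So \(f\) is colored at the end with
probability at least \(1-2\gamma\).

The colored copies of \(e\) have distinct colors.  Hence \(\P[e\in A_0(x)]\) is
their expected number divided by \(q\).  This is at most \(\lambda x_e/q\).  By
Lemma~\ref{lem:good} it is at least
\((1-2\gamma)^2(1-\gamma)x_e\ge(1-5\gamma)x_e\).
\end{proof}

\section{Growth of Disagreement}\label{sec:disagreement}

\begin{lemma}[Stretch of the recoloring sampler]\label{lem:stretch}
The map \(A_0\) has stretch at most
\[
  q(4q+2)\bigl(3q^{3s+1}/\rho\bigr)^T
  =\exp\exp O(\gamma^{-3}\log(1/\gamma)).
\]
\end{lemma}

\begin{proof}
Condition on the Poisson processes.  The sampler can be run on any set of
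copies.  By \eqref{eq:copies} and the triangle inequality, it suffices to
compare two sets that differ in one copy and to multiply the result by
\(\lambda\le q\).

Call a vertex \emph{marked} if some copy at it differs between the two runs,
either in its presence in \(H\) or in its color.  The extra copy can push only
its own two ends over the degree bound.  So the two graphs differ in at most
\(2q+1\) copies, and at most \(4q+2\) vertices are marked initially.

The effect of the local step at a vertex \(v\) is determined by the shared
randomness and by the copies, with their colors, that meet vertices within
distance \(3s\) of \(v\).  If none of those vertices is marked, then \(v\)
stays unmarked.  So this step multiplies the number of marked vertices by at
most \(q^{3s+1}\).

Condition on the two colorings after the local step, let \(W\) be the marked
set, and condition on the pair \(\{a,c\}\).  The cut step marks no new vertex.
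If an \(ac\)-component of the first run avoids \(W\) after the cuts, then it is
also a component of the second run, and it uses the same coin.  Thus every
newly marked vertex lies in the first run's component of some vertex of \(W\).
The cuts are independent of the conditioning, so each such component has at
most \(1+2/\rho\le3/\rho\) vertices in expectation.

Each round therefore multiplies the expected number of marked vertices by at
most \(3q^{3s+1}/\rho\).  At the end, both ends of any edge on which the outputs
differ are marked, and each vertex meets at most two such edges.  So the
distance between the outputs is at most the number of marked vertices.  The
asymptotic form follows from \(\log T=O(s^3\log q)\).
\end{proof}

\section{The Splitting Bound}\label{sec:splitting}

We now turn to matroid intersection.  Let \(M_1,M_2\) be loopless matroids on a
finite set \(\Omega\).  For \(c\in\R_{\ge0}^\Omega\), let \(\opt(c)\) be the
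maximum weight of a common independent set.

\begin{theorem}[Stable optimizer]\label{thm:optimizer}
For \(\beta,\sigma\in(0,1)\), there is a random map \(c\mapsto I(c)\) from
\(\R_{\ge0}^\Omega\) to common independent sets, with \(I(c)\) contained in the
support of \(c\), such that
\begin{align}
  \E\,c(I(c))&\ge(1-\sigma)\opt(c)-3\beta\,c(\Omega),\label{eq:value}\\
  \E\abs{I(c)\triangle I(\tilde c)}
  &\le\frac9{\beta\sigma}\,\abs{\{f:c_f\ne\tilde c_f\}}.\label{eq:stable}
\end{align}
\end{theorem}

We break ties between sets of maximum weight by taking the lexicographically
smallest indicator vector.  An element of weight zero is then never chosen.
Call an element \emph{one-sided} if it is a coloop of at least one of the two
matroids.

\begin{lemma}[One-sided elements]\label{lem:one-sided}
In any weighted matroid intersection problem, changing the weight of one
element changes the optimal set in at most two one-sided elements.
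\end{lemma}

\begin{proof}
A small perturbation, common to the two weight vectors, realizes the
tie-breaking rule and makes both optima unique.  Let \(a\) be the changed
element, and suppose that the optima \(J,J'\) differ.  Then one is the unique
best set containing \(a\), and the other is the unique best set avoiding \(a\).
For a suitable weight of \(a\) they are the only two optimal sets.  So
\(z=(\one_J+\one_{J'})/2\) lies in the relative interior of a one-dimensional
face of the intersection polytope.

For each matroid \(i\), the sets \(S\) with \(z(S)=r_i(S)\) are closed under
union and intersection.  By standard uncrossing, their indicators are spanned
by those of a maximal chain among them.  Let \(\cC_i\) be the family of
consecutive differences of this chain.  The directions of the face are exactly
the vectors \(d\) supported on \(J\triangle J'\) with \(d(C)=0\) for all \(C\)
in \(\cC_1\) or \(\cC_2\).

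Form a directed multigraph with a node for each member of \(\cC_1\), a node for
each member of \(\cC_2\), and an extra node \(*\).  Each \(f\in J\triangle J'\)
is an arc from its class in \(\cC_1\) to its class in \(\cC_2\), with \(*\)
used in place of a class that does not exist.  The directions of the face are
then the circulations of this graph.  They form a one-dimensional space spanned
by \(\one_J-\one_{J'}\), which is nonzero on every arc.  Hence the arcs form a
single undirected cycle, and at most two of them meet \(*\).

Finally, let \(f\in J\triangle J'\) be a coloop of matroid \(i\).  For every
\(S\ni f\) we have \(z(S)\le r_i(S\setminus f)+1/2<r_i(S)\).  So \(f\) lies in
no class of \(\cC_i\), and its arc meets \(*\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimizer}]
Independently for each \(f\), draw \(U_f\) uniformly from \([0,1]\), and
\emph{split} \(f\) with probability \(\beta\).  An unsplit element gets weight
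\(c_f(1+\sigma U_f)\).  A split element is replaced by two halves \(f^1,f^2\),
each of weight \(2c_fU_f\).  The half \(f^i\) takes the place of \(f\) in
\(M_i\) and is a coloop in the other matroid.  Solve this weighted matroid
intersection problem, and let \(I(c)\) be the set of unsplit elements in its
optimum.

The unsplit part of an optimal set for \(c\) is feasible in the new problem.
So the new optimum has expected weight at least \(\opt(c)-\beta c(\Omega)\).
All halves together have expected weight \(2\beta c(\Omega)\).  Therefore
\((1+\sigma)\E\,c(I(c))\ge\opt(c)-3\beta c(\Omega)\), which gives
\eqref{eq: value}.

For \eqref{eq:stable}, we may assume that \(c\) and \(\tilde c\) differ in one
element \(a\).  Let \(h_f\) be the number of halves of \(f\) on which the two
optima differ, with \(h_f=0\) if \(f\) is unsplit.  At most two weights change
in the new problem, so Lemma~\ref{lem:one-sided} gives
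\begin{equation}\label{eq:halves}
  \sum_f h_f\le4 .
\end{equation}

Fix \(f\ne a\) with \(c_f>0\), and condition on the randomness of all other
elements.  For \(X\subseteq\{1,2\}\), let \(V_X\) be the largest weight of a
feasible set that uses neither \(f\) nor its halves, and to which \(f\) can be
added in matroid \(i\) for each \(i\in X\).  Put
\(\kappa_X=V_\emptyset-V_X\ge0\), and define \(\tilde\kappa_X\) in the same way
from \(\tilde c\).  Let
\[
  R=2c_f,\qquad
  \Delta=\bigl|\min(\kappa_{\{1,2\}},R)-\min(\tilde\kappa_{\{1,2\}},R)\bigr| .
\]

If \(f\) is unsplit, then almost surely it is chosen exactly when its weight
exceeds \(\kappa_{\{1,2\}}\), respectively \(\tilde\kappa_{\{1,2\}}\).  Its
weight is uniform on an interval of length \(\sigma c_f\) inside \([0,R]\).
Hence
\begin{equation}\label{eq:unsplit}
  \P[f\in I(c)\triangle I(\tilde c)]\le\frac{\Delta}{\sigma c_f}.
\end{equation}

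If \(f\) is split and its halves have weight \(t\), then the optimal weight is
\(V_\emptyset+F(t)\), where
\[
  F(t)=\max_{X\subseteq\{1,2\}}\bigl(\abs X\,t-\kappa_X\bigr).
\]
We have \(F(0)=0\).  For all but finitely many \(t\), the derivative \(F'(t)\)
is the number of chosen halves of \(f\).  Define \(\tilde F\) likewise.  Assume
\(\Delta>0\) and, by symmetry, \(\kappa_{\{1,2\}}<\tilde\kappa_{\{1,2\}}\).
Then \(\kappa_{\{1,2\}}<R\), and
\[
  F(R)\ge2R-\kappa_{\{1,2\}},
  \qquad
  \tilde F(R)\le2R-\min(\tilde\kappa_{\{1,2\}},R).
\]
It follows that
\[
  \E\,h_f
  \ge\frac\beta R\int_0^R\abs{F'(t)-\tilde F'(t)}\,dt
  \ge\frac\beta R\bigl(F(R)-\tilde F(R)\bigr)
  \ge\frac{\beta\Delta}{2c_f}.
\]
Together with \eqref{eq:unsplit}, this gives
\(\P[f\in I(c)\triangle I(\tilde c)]\le2\,\E h_f/(\beta\sigma)\), which also
holds when \(\Delta=0\).  Remove the conditioning, sum over \(f\), and use
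\eqref{eq:halves}.  Counting \(a\) itself, the expected distance is at most
\(1+8/(\beta\sigma)\le9/(\beta\sigma)\).
\end{proof}

\section{The Two-Matroid Sampler}\label{sec:two}

Let \(P\) and \(w\) be as in Theorem~\ref{thm:matroid}.  Delete all loops,
since every point of \(P\) vanishes on them.  Fix \(\gamma\in(0,1/8]\), and in
this section put
\[
  K=\lceil\gamma^{-2}\rceil,\qquad
  \sigma=\gamma,\qquad
  \beta=\frac\gamma{3K},\qquad
  L=\frac9{\beta\sigma},\qquad
  T=\lceil K^2/\gamma^2\rceil .
\]
Draw Poisson copies with rate \(K\), and let \(\Omega\) be the set of all
copies.  The copies of \(e\) have weight \(w_e\) and are parallel in both
matroids.

We first show that the uniform vector \(1/K\) on \(S(x)\) is nearly feasible.
Related estimates for \(K\)-fold matroid unions appear in \cite{AGP25}.

\begin{lemma}[Sampling loss]\label{lem:sampling}
For \(x\in P\), there is a vector \(y\in[0,1/K]^{S(x)}\), determined by
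\(S(x)\), that lies in both matroid polytopes and satisfies
\[
  \E\sum_{f\in S(x)}w_f\Bigl(\frac1K-y_f\Bigr)\le\gamma\,w\cdot x .
\]
\end{lemma}

\begin{proof}
Consider one matroid, with rank function \(r\), and fix \(Y\subseteq E\).  Let
\(N_t(e)\) be independent Poisson processes with rates \(x_e\).  For integers
\(j\ge0\), put
\[
  D_j(t)=\max_{S\subseteq Y}\bigl(N_t(S)-j\,r(S)\bigr),
  \qquad
  u_j(t)=\E D_j(t).
\]
By submodularity, the union \(S_j\) of all maximizers is a maximizer.  An
arrival at \(e\) raises the integer \(D_j\) by one if \(e\in S_j\), and leaves
it unchanged otherwise.  Using \(S_j\) in the definition of \(D_{j-1}\) gives
\(x(S_j)\le r(S_j)\le D_{j-1}-D_j\).  Thus
\[
  u_0(t)=t\,x(Y),\qquad
  u_j(0)=0,\qquad
  u_j'\le u_{j-1}-u_j\quad(j\ge1).
\]
The functions \(\bar u_j(t)=x(Y)\,\E(\Poi(t)-j)^+\) satisfy these relations
with equality.  By induction on \(j\), the function \(\exp(t)(u_j-\bar u_j)\)
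is nonincreasing, so \(u_j\le\bar u_j\).  In particular,
\(u_K(K)\le x(Y)\sqrt K/2\).

Let \(N=N_K\) count the copies in \(S(x)\).  The points of the matroid polytope
below \(N/K\) form a polymatroid, whose rank at \(Y\) is
\[
  \min_{S\subseteq Y}\bigl(r(S)+N(Y\setminus S)/K\bigr)
  =\bigl(N(Y)-D_K(K)\bigr)/K .
\]
The greedy algorithm gives a point \(z\) of this polymatroid that attains the
rank on every level set \(Y=\{e:w_e>\theta\}\).  Integrating over
\(\theta\ge0\) yields
\[
  \E\,w\cdot(N/K-z)\le\frac{w\cdot x}{2\sqrt K}.
\]
Take the coordinatewise minimum of the points obtained for the two matroids,
and divide each coordinate equally among its copies.  The loss is at most the
sum of the two losses, and \(1/\sqrt K\le\gamma\).
\end{proof}

The sampler keeps a multiplier \(\theta_f^t\in[0,1]\) for each \(f\in S(x)\),
starting from \(\theta_f^1=0\).  In round \(t=1,\ldots,T\), it sets
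\(c_f^t=w_f\theta_f^t\) on \(S(x)\) and \(c_f^t=0\) elsewhere.  It computes
\(I_t=I(c^t)\) with a fresh instance of the stable optimizer, and it updates
\[
  g_f^t=\frac1K-\one\{f\in I_t\},
  \qquad
  \theta_f^{t+1}=\min\Bigl(1,\bigl(\theta_f^t+g_f^t/\sqrt T\bigr)^+\Bigr).
\]
Let \(n_f\) be the number of rounds in which \(f\) is chosen.  Finally, the
sampler draws \(\tau\) uniformly from \([T]\), and it keeps each
\(f\in I_\tau\) with probability \(\min(1,T/(Kn_f))\).  Its output \(A_1(x)\)
is the set of elements with a kept copy, which is independent in both matroids.

\begin{lemma}[Accuracy and stretch]\label{lem:two}
The map \(A_1\) has stretch at most \(K(1+L)^T\).  For \(x\in P\), its
marginals are at most \(x\), and \(\E\,w(A_1(x))\ge(1-4\gamma)\,w\cdot x\).
\end{lemma}

\begin{proof}
Write \(S=S(x)\), so that \(\E\,w(S)=K\,w\cdot x\).  Given the \(T\) rounds, a
copy \(f\in S\) is kept with probability \(\min(n_f/T,1/K)\), and at most one
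copy of each element is kept.  Hence \(\P[e\in A_1(x)]\le x_e\), and
\begin{equation}\label{eq:loss}
  w\cdot x-\E\,w(A_1(x))
  =\frac1T\,\E\sum_{f\in S}w_f\Bigl(\sum_{t=1}^Tg_f^t\Bigr)^+ .
\end{equation}
For each \(\theta\in[0,1]\), the update rule and \(\abs{g_f^t}\le1\) give
\[
  (\theta_f^{t+1}-\theta)^2
  \le(\theta_f^t-\theta)^2
  +\frac2{\sqrt T}\,g_f^t(\theta_f^t-\theta)+\frac1T .
\]
Summing over \(t\) and maximizing over \(\theta\), we obtain
\begin{equation}\label{eq:regret}
  \Bigl(\sum_tg_f^t\Bigr)^+\le\sum_t\theta_f^tg_f^t+\sqrt T .
\end{equation}

Take \(y\) from Lemma~\ref{lem:sampling}.  Edmonds' theorem gives
\(\opt(c^t)\ge c^t\cdot y\).  We have
\(\sum_fw_f\theta_f^tg_f^t=c^t(S)/K-c^t(I_t)\) and \(0\le c^t\le w\).  By
\eqref{eq:value}, the expectation of this quantity, conditional on the copies
and the earlier rounds, is at most
\[
  \sum_{f\in S}w_f\Bigl(\frac1K-y_f\Bigr)+\frac\sigma K\,w(S)+3\beta\,w(S).
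\]
Each of these three terms has expectation at most \(\gamma\,w\cdot x\).  The
last term of \eqref{eq:regret} contributes
\((K/\sqrt T)\,w\cdot x\le\gamma\,w\cdot x\) to \eqref{eq:loss}.  This proves
the bound on the weight.

For the stretch, compare inputs \(x\) and \(x'\).  Let \(Z_t\) consist of
\(S(x)\triangle S(x')\) and all copies on which one of \(I_1,\ldots,I_t\)
differs between the runs.  The two vectors \(c^{t+1}\) agree outside \(Z_t\).
Since round \(t+1\) uses fresh randomness, \eqref{eq:stable} gives
\(\E\abs{Z_{t+1}}\le(1+L)\E\abs{Z_t}\).  The final decisions agree outside
\(Z_T\), and \(\E\abs{Z_0}=K\norm{x-x'}_1\) by \eqref{eq:copies}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Run the recoloring sampler with \(\gamma=\varepsilon/5\).  By
Lemma~\ref{lem:marginals}, its marginals on \(P(G)\) are at least
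\((1-\varepsilon)x\).  Lemma~\ref{lem:stretch} bounds its stretch, and
Lemma~\ref{lem:thinning} gives the required scheme.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Build a graph \(\widehat G\) with vertices \(v^1,\ldots,v^{b_v}\) for each
\(v\in V\).  For each edge \(e=uv\), add all \emph{direct} edges \(u^iv^j\).
Also add two vertices \(e_u,e_v\), the \emph{middle} edge \(e_ue_v\), and all
\emph{outer} edges \(u^ie_u\) and \(e_vv^j\).  Given a matching of
\(\widehat G\), select \(e\) if the matching contains a direct edge of \(e\) or
two outer edges of \(e\).  The selected set obeys the degree bounds, and this
map does not increase symmetric differences.

Put \(\eta=\varepsilon/4\) and \(\delta_1=\eta\).  Let \(q_i\) be the number of
colors in the recoloring sampler with \(\gamma=\delta_i/5\), and set
\(\tau_i=\eta/q_i^2\) and \(\delta_{i+1}=\eta\tau_i\).  Then
\(2\tau_i\le\delta_i\), and the intervals \((\tau_i,\delta_i/\eta)\) are
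disjoint.  As part of the seed, draw \(i\) uniformly from
\(\{1,\ldots,\lceil1/\eta\rceil\}\), and write \(\delta,q,\tau\) for its
parameters.  For \(x\in P_b(G)\), let
\[
  x_e^{\mathrm{lo}}=\min\bigl(x_e,(2\tau-x_e)^+\bigr),
  \qquad
  x_e^{\mathrm{hi}}=(x_e-\delta)^+ .
\]
These vectors have disjoint supports.  Their sum is at most \(x\), so it lies
in \(P_b(G)\).  Define \(\widehat x\) to be \(x_e^{\mathrm{lo}}/(b_ub_v)\) on
each direct edge of \(e\), \(x_e^{\mathrm{hi}}/b_u\) and
\(x_e^{\mathrm{hi}}/b_v\) on the outer edges at \(e_u\) and \(e_v\), and
\(1-x_e^{\mathrm{hi}}\) on the middle edge.  The map \(x\mapsto\widehat x\) is
\(4\)-Lipschitz in \(\ell_1\).

To see that \(\widehat x\in P(\widehat G)\), draw a feasible edge set with
marginals \(x^{\mathrm{lo}}+x^{\mathrm{hi}}\).  Independently at each \(v\),
assign its chosen edges to uniformly random distinct vertices \(v^j\).
Represent a chosen edge by a direct edge if it lies in the support of
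\(x^{\mathrm{lo}}\), and by two outer edges otherwise.  Then add every middle
edge whose ends are uncovered.  This matching has marginals \(\widehat x\).

Apply the recoloring sampler to \(\widehat x\).  If \(x_e\ge\delta/\eta\), then
\(e\) is selected whenever \(e_u\) is covered by an outer edge and \(e_v\) is
covered.  The vertex \(e_v\) has fractional degree \(1\), so it is uncovered
with probability at most \(\delta\).  Thus \(e\) is selected with probability
at least
\[
  (1-\delta)(x_e-\delta)-\delta\ge(1-3\eta)x_e .
\]
If \(x_e\le\tau\), let \(Z\) count the direct edges of \(e\) in the output.  It
is at most the number \(N\) of their sampled copies, which is Poisson with mean
at most \(qx_e\).  Therefore
\[
  \P[Z\ge1]\ge\E Z-\E\,N(N-1)\ge(1-\delta)x_e-q^2x_e^2\ge(1-2\eta)x_e .
\]
For each \(e\), one of these two cases applies for all but at most one index
\(i\).  So the marginals are at least
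\((1-\eta)(1-3\eta)x\ge(1-\varepsilon)x\).  By Lemma~\ref{lem:stretch}, the
stretch is bounded in terms of \(\varepsilon\), and Lemma~\ref{lem:thinning}
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Apply Lemma~\ref{lem:two} with \(\gamma=\varepsilon/4\).  Then
\(K=O(\varepsilon^{-2})\), \(L=O(\varepsilon^{-4})\), and
\(T=O(\varepsilon^{-6})\), which gives the first statement.

For the second, call the stable optimizer once, with weights \(w\) on \(S(x)\)
and zero elsewhere.  An element is output only if it has a copy in \(S(x)\), so
its marginal is at most \(Kx_e\).  By \eqref{eq:value} and
Lemma~\ref{lem:sampling}, the expected weight is at least
\(((1-\gamma)^2-\gamma)\,w\cdot x\ge(1-\varepsilon)\,w\cdot x\).  By
\eqref{eq:copies} and \eqref{eq:stable}, the stretch is at most
\(KL=O(\varepsilon^{-6})\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
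For \(m\ge2\), take two paths \(u_1\cdots u_{2m}\) and \(v_1\cdots v_{2m}\),
and two further vertices \(a,c\).  Let \(x\) equal \(1/2\) on both paths and on
the edges \(u_1v_{2m}\) and \(u_{2m}v_1\).  Let \(y\) equal \(1/2\) on both
paths and on the edges \(u_1a\), \(av_1\), \(u_{2m}c\), and \(cv_{2m}\).  The
union of the supports is bipartite, each support is an even cycle, and
\(\norm{x-y}_1=3\).

A perfect matching of the first cycle contains both or neither of \(u_1u_2\)
and \(v_1v_2\).  A perfect matching of the second contains exactly one of them.
So any two such matchings differ on all \(2m-1\) edges of one of the paths.

Apply a scheme as in Theorem~\ref{thm:matching} to \((1-\varepsilon)x\) and
\((1-\varepsilon)y\), or a map as in Theorem~\ref{thm:matroid} with \(w=\one\)
to \(x\) and \(y\).  In either case each output lies in its cycle, and its
expected size falls short of perfect by at most \(\varepsilon(2m+1)\).  If
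\(\varepsilon\le1/(8m+4)\), then both outputs are perfect with probability at
least \(1/2\).  The stretch is then at least \((2m-1)/6\).  The graph has
\(4m+2\) vertices, and both claims follow.
\end{proof}

\end{document}
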